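\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\n{{\mathbf{n}}}
\newcommand\E{{\mathrm{E}}}
\newcommand\M{{\mathrm{M}}}
\renewcommand\P{{\mathrm{P}}}
\newcommand\X{{\mathcal{X}}}
\newcommand\G{{\mathcal{G}}}
\newcommand\eps{{\varepsilon}}
\newcommand\dist{{\operatorname{dist}}}
\newcommand\inn{{\operatorname{in}}}
\newcommand\out{{\operatorname{out}}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Schr\"odinger maps below the threshold]{Schr\"odinger maps below the threshold. Solitary waves and the failure of scattering}
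\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wave maps from $\R^{1+2}$ to a compact manifold are global and scatter when their energy is less than that of every non-constant harmonic sphere in the target. The threshold conjecture predicts the same for Schr\"odinger maps from $\R\times\R^2$ to $S^2$, where the threshold is $4\pi$. We show that the scattering assertion of this conjecture is false. There is an energy $E_c$, with $2\sqrt3\,\pi\le E_c\le\frac{56}{15}\pi$, such that every energy between $E_c$ and $8\pi$ is attained by an orbitally stable set of smooth solitary waves of degree zero. We also exhibit an explicit open set of data which do not scatter. For an arbitrary compact K\"ahler target with somewhere positive holomorphic sectional curvature, we show that spacetime bounds fail above an energy determined by that curvature, whether or not there are harmonic spheres.
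\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the large data problem for two-dimensional Schr\"odinger maps, and the extent to which it resembles the corresponding problem for wave maps. For wave maps into hyperbolic space, the program of Tao \cite{tao} (see also \cite{ks}) has two halves: a failure of spacetime bounds produces an almost periodic solution of minimal energy, and a Liouville theorem excludes such solutions. For compact targets, Sterbenz and Tataru \cite{st} proved global regularity and scattering below the least energy of a non-constant harmonic sphere. Schr\"odinger maps have been expected to behave in the same way. We will show that the Liouville theorem, and with it scattering, fails for them. We begin with the definitions.

Let $S^2\subset\R^3$ be the unit sphere, with north pole $\n:=(0,0,1)$. By \emph{classical data} we mean a map $u:\R^2\to S^2$ with $u-\n\in H^k$ for all $k$. A \emph{classical Schr\"odinger map} on an interval $I$ is a map $\phi:I\times\R^2\to S^2$, with $\phi-\n\in C(I;H^k)$ for all $k$, which solves
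\begin{equation}\label{sm}
\partial_t\phi=\phi\times\Delta\phi .
\end{equation}
All classical data have a unique maximal development of this type \cite{ssb}, \cite{mcg}. The flow conserves the \emph{energy} and the \emph{mass}
$$\E(u):=\E_1(u)+\E_2(u),\quad \E_j(u):=\frac12\int_{\R^2}|\partial_ju|^2,\qquad \M(u):=\int_{\R^2}(1-u_3)=\frac12\|u-\n\|_{L^2}^2,$$
as well as the \emph{degree}
$$\deg u:=\frac1{4\pi}\int_{\R^2}q(u),\qquad q(u):=u\cdot(\partial_1u\times\partial_2u).$$
Since $|q(u)|\le\frac12|\nabla u|^2$, we have $\E(u)\ge4\pi|\deg u|$. The maps for which equality holds are precisely the finite energy harmonic maps.

Three symmetries of \eqref{sm} will be used, all of which preserve the energy:
\begin{itemize}
\item translations in space;
\item the rotations $\mathrm{Rot}_\alpha$ of the target by an angle $\alpha$ about the axis $\n$;
\item the scaling $\phi(t,x)\mapsto\phi(t/\lambda^2,x/\lambda)$.
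\end{itemize}

\begin{definition}[Dispersal]
A global classical Schr\"odinger map \emph{disperses} if for every $R>0$ one has
$$\liminf_{t\to+\infty}\ \sup_{x_0\in\R^2}\int_{|x-x_0|\le R}|\nabla\phi(t,x)|^2\,dx=0 .$$
\end{definition}

This is weaker than both of the usual meanings of scattering. One of these is that $\nabla\phi\in L^4_{t,x}$. The other is that the components of $\nabla\phi$ in a suitable orthonormal frame approach a free Schr\"odinger wave in $L^2$.

\begin{conjecture}[Threshold conjecture]\label{conj}
The maximal development of classical data with energy less than $4\pi$ is global, and scatters. In particular, it disperses.
\end{conjecture}

See \cite{bikt2}, \cite{smith}, \cite{ds} for formulations and discussion. A stronger version allows all data of degree zero with energy less than $8\pi$; the analogue of that version for wave maps is a theorem \cite{lo}. Bejenaru, Ionescu, Kenig and Tataru proved the conjecture for small energy \cite{bikt1} and for equivariant data \cite{bikt2}. Conditional results without symmetry are in \cite{smith}, \cite{ds}, \cite{ch}. Blowup occurs at energies slightly above $4\pi$ \cite{mrr}, \cite{per}, \cite{jxyz}.

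Our results involve one more conserved quantity, which vanishes for equivariant maps.

\subsection{The momentum}

Let $\X$ be the set of maps $u:\R^2\to S^2$ with $u-\n\in H^1$, $\deg u=0$ and $\E(u)<8\pi$, equipped with the $H^1$ metric. For $u\in\X$ we define the \emph{momentum} (in the $x_1$ direction) by
\begin{equation}\label{pdef}
\P(u):=\int_\R a_u(s)\,ds,\qquad a_u(s):=\int_{\{x_2>s\}}q(u)\,dx .
\end{equation}
Thus $a_u(s)$ is the area enclosed by the loop $u(\cdot,s)$. We will see that the integral converges and is conserved.

To motivate what follows, suppose that $u$ is close to $\n$ and write $z=u_1+iu_2$. To leading order \eqref{sm} is the free equation $\partial_tz=i\Delta z$, and
$$\E\approx\tfrac12\|\nabla z\|_{L^2}^2,\qquad \M\approx\tfrac12\|z\|_{L^2}^2,\qquad \P\approx\tfrac12\operatorname{Im}\int\bar z\,\partial_1z .$$
Free waves obey $\P^2\le\E\M$, so one expects the same of any solution that disperses. The inequality is nearly saturated by slowly modulated plane waves
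$$z\approx\eps e^{i(x_1-t)}w(\eps^2t,\eps(x_1-2t),\eps x_2),$$
and for these the nonlinearity decides whether it holds. The envelope $w$ formally solves the focusing cubic nonlinear Schr\"odinger equation (NLS)
$$i\partial_\tau w+\Delta w+\tfrac12|w|^2w=0,$$
and the energy of the map is approximately $\frac12\|w\|_{L^2}^2$. This NLS has the soliton $w=\sqrt2e^{i\tau}Q$, where $Q$ is the positive radial decaying solution of $-\Delta Q+Q=Q^3$ on $\R^2$. The corresponding energy is
\begin{equation}\label{townes}
E_*:=\|Q\|_{L^2}^2=\inf_{0\ne f\in H^1}\frac{2\|f\|_{L^2}^2\|\nabla f\|_{L^2}^2}{\|f\|_{L^4}^4},
\end{equation}
where the second equality is due to Weinstein \cite{w1}. For $f=(1+|x|^2)^{-2}$ the integrals of $f^2$, $|\nabla f|^2$, $f^4$ are $\pi/3$, $4\pi/5$, $\pi/7$. Hence
$$E_*\le\tfrac{56}{15}\pi<4\pi .$$
(Numerically $E_*\approx11.70$, while $4\pi\approx12.57$.)

This suggests studying the best constant
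\begin{equation}\label{kappa}
\kappa(E):=\sup\Big\{\frac{|\P(u)|}{\sqrt{\E(u)\M(u)}}:\ u\in\X,\ 0<\E(u)\le E\Big\}
\end{equation}
for $0<E<8\pi$, together with the energy at which it starts to exceed $1$, and the set of extremisers:
\begin{align*}
E_c&:=\inf\{E:\kappa(E)>1\},\\
\G_E&:=\{U\in\X:\ \E(U)=E,\ \M(U)=1,\ \P(U)=\kappa(E)\sqrt E\}.
\end{align*}

\subsection{Main results}

Our first theorem produces almost periodic solutions below the threshold.

\begin{theorem}[Stable solitary waves]\label{main}
We have
$$2\sqrt3\,\pi\le E_c\le E_*<4\pi .$$
For every $E\in(E_c,8\pi)$ the following hold.
\begin{itemize}
\item[(i)] (Existence) The set $\G_E$ is non-empty, and is compact in $\X$ modulo translations.
\item[(ii)] (Solitary waves) Each $U\in\G_E$ is smooth, and $U-\n$ decays exponentially together with all its derivatives. There are $c>0$ and $\omega>c^2/4$, depending on $U$, such that
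$$\phi(t,x)=\mathrm{Rot}_{\omega t}\,U(x_1-ct,x_2)$$
is a global classical Schr\"odinger map.
\item[(iii)] (Stability) For every $\eps>0$ there is a $\delta>0$ such that every classical Schr\"odinger map with $\dist_{H^1}(\phi(0),\G_E)<\delta$ obeys $\dist_{H^1}(\phi(t),\G_E)<\eps$ throughout its lifespan.
\end{itemize}
In particular, Conjecture \ref{conj} is false.
\end{theorem}

The failure of scattering is not confined to a neighbourhood of these waves.

\begin{theorem}[An obstruction to dispersal]\label{obstruct}
Let $\phi$ be a classical Schr\"odinger map on $I$ whose data lie in $\X$ and obey $\P^2>\E\M$. Then there are $R,\eta>0$ such that
$$\sup_{x_0\in\R^2}\int_{|x-x_0|\le R}|\nabla\phi(t,x)|^2\,dx\ge\eta\qquad\hbox{for all }t\in I .$$
The classical data which obey the hypothesis form an open set in the $H^1$ topology. This set contains data of every energy in $(E_c,8\pi)$, and no data of energy less than $E_c$.
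\end{theorem}

For instance, the hypothesis holds for small $\eps>0$ when
\begin{equation}\label{example}
\phi(0)=(\sin\rho\cos x_1,\ \sin\rho\sin x_1,\ \cos\rho),\qquad \rho=\frac{\sqrt{23}\,\eps}{(1+\eps^2|x|^2)^2},
\end{equation}
and the energy of these data tends to $\frac{23}6\pi<4\pi$.

The last theorem shows that the mechanism is governed by curvature, and operates in the absence of harmonic spheres. Let $N$ be a compact K\"ahler manifold with complex structure $J$. Classical Schr\"odinger maps into $N$ are defined as before, with \eqref{sm} replaced by $\partial_t\phi=J\tau(\phi)$, where $\tau$ is the tension field, and with $\n$ replaced by any point of $N$. Adapting the terminology of \cite{tao}, call $E$ \emph{good} if $\|\nabla\phi\|_{L^4(I\times\R^2)}$ is bounded uniformly over all classical Schr\"odinger maps into $N$ of energy at most $E$, and \emph{bad} otherwise.

\begin{theorem}[General targets]\label{general}
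Suppose that the largest holomorphic sectional curvature of $N$ at a point $p$ is $K>0$.
\begin{itemize}
\item[(i)] Every energy $E>E_*/K$ is bad.
\item[(ii)] Suppose also that $N$ is a surface whose metric is rotationally symmetric near $p$. Then for all small $\eps>0$ there is a global classical Schr\"odinger map, with values within $O(\eps)$ of $p$ and with energy $E_*/K+O(\eps)$, such that $|\nabla\phi|(t,x)=|\nabla\phi|(0,x_1-2t,x_2)$.
\end{itemize}
\end{theorem}

Thus spacetime bounds at all energies require the holomorphic sectional curvature to be non-positive. Every closed oriented surface of positive genus carries metrics as in (ii), although it contains no harmonic sphere, so that \cite{st} applies to wave maps of every energy. For any metric on $S^2$ with maximal curvature $K$, a non-constant harmonic sphere has energy at least the area of the target, which is at least $4\pi/K$ by Gauss--Bonnet. So for every such metric, the spacetime bounds fail at all energies above $\frac{14}{15}$ of the harmonic map threshold.

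\subsection{Earlier work, and what remains open}

Solitary waves of this kind have been observed in the physics of ferromagnets. Cooper \cite{cooper} computed numerically a branch which runs from a droplet of spin waves to a pair of harmonic maps of opposite degree. Ivanov, Zaspel and Yastremsky \cite{izy} studied the small amplitude end by formal asymptotics, and noticed that its energy lies below $4\pi$. We know of no earlier proof of existence or stability, and the consequence for Conjecture \ref{conj} does not seem to have been drawn. Travelling waves for the equation with easy-plane anisotropy were constructed by Lin and Wei \cite{lw}.

The description of the momentum through $q(u)$ goes back to Papanicolaou and Tomaras \cite{pt}. Equality in Lemma \ref{lines}(ii) below is the dispersion law of the one-dimensional solitons of Tjon and Wright \cite{tw}. The variational argument follows the scheme of Lions \cite{lions} and Cazenave--Lions \cite{cl}, and the proof of Theorem \ref{general}(i) uses the standard method for justifying modulation equations, as in \cite{ksm}.

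We do not decide the global regularity half of Conjecture \ref{conj}, which is why the stability statement refers to the lifespan. Nor do we identify $E_c$ exactly; we expect that $E_c=E_*$, and that this is the true scattering threshold. Our results say nothing against large data scattering for the hyperbolic plane, where the limiting NLS is defocusing.

\section{Notation}

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ for a constant $C$, and indicate further dependencies of $C$ by subscripts or in the text. Repeated indices $j=1,2$ are summed. We write $B(x_0,R)$ for discs in $\R^2$, and $\Pi(y):=y/|y|$ for the projection of $\R^3\setminus\{0\}$ to $S^2$.

A map is \emph{compactly supported} if it equals $\n$ outside a compact set. Smooth compactly supported maps are dense among all maps $u:\R^2\to S^2$ with $u-\n\in H^1$. (Cut off along a large circle as in Section \ref{split-sec}, then mollify and project as in \cite{su}.) The map $u\mapsto q(u)$ is continuous from this space to $L^1$, so the degree is integer-valued and locally constant.

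We will use the function
$$\Theta(a):=\frac{(a/4)^2}{\sin^2(a/4)},\qquad |a|<4\pi,$$
which is even and increases on $[0,4\pi)$ from $\Theta(0)=1$.

\section{Overview of argument}

Here we deduce Theorems \ref{main} and \ref{obstruct} from five propositions. The first three are proven in Section \ref{mom-sec} and the other two in Section \ref{ext-sec}. Theorem \ref{general} is independent of these, and is proven in Section \ref{gen-sec}.

\begin{proposition}[Basic properties of the momentum]\label{basic}
The functional $\P$ is well defined, continuous and translation invariant on $\X$, and has the following properties.
\begin{itemize}
\item[(i)] (Upper bound) $\P^2\le\Theta(\sqrt{\E_1\E_2})\,\E\M$.
\item[(ii)] (Dilations) Replacing $u(x)$ by $u(x_1/\lambda_1,x_2/\lambda_2)$ multiplies $\E_1,\E_2,\M,\P$ by $\lambda_2/\lambda_1$, $\lambda_1/\lambda_2$, $\lambda_1\lambda_2$, $\lambda_2$ respectively, provided the new map has energy less than $8\pi$. The reflection $x_1\mapsto-x_1$ changes the sign of $\P$.
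\item[(iii)] (First variation) If $u\in\X$, $\zeta\in C_c^\infty(\R^2;\R^3)$ and $u_\eps:=\Pi(u+\eps\zeta)$, then for small $\eps$
$$\frac d{d\eps}\P(u_\eps)=-\int_{\R^2}\partial_\eps u_\eps\cdot(u_\eps\times\partial_1u_\eps).$$
\item[(iv)] (Conservation) $\P$ is constant along classical Schr\"odinger maps with data in $\X$.
\end{itemize}
\end{proposition}

In particular $\kappa$ is finite and non-decreasing, and the ratio in \eqref{kappa} is scale invariant. For $0\le E<8\pi$ we write $\kappa_+(E):=\lim_{E'\downarrow E}\kappa(E')$.

\begin{proposition}[Location of $E_c$]\label{location}
We have $\kappa\ge1$ everywhere, $\kappa(2\sqrt3\,\pi)=1$, and $\kappa(E)>1$ for $E>E_*$.
\end{proposition}

\subsection{Non-vanishing}

The next statement makes precise the idea that a dispersed map obeys the linear inequality.

\begin{proposition}[Non-vanishing]\label{nonvan}
Let $E_0<8\pi$ and $M_0,\eta_0>0$. There are $R,\eta>0$ such that for every $u\in\X$ with
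$$\E(u)\le E_0,\qquad \M(u)\le M_0,\qquad |\P(u)|\ge\sqrt{\E(u)\M(u)}+\eta_0,$$
there is an $x_0\in\R^2$ with
$$\int_{B(x_0,1)}|u-\n|^2\ge\eta,\qquad \int_{B(x_0,R)}|\nabla u|^2\ge\eta .$$
\end{proposition}

Together with the conservation laws, this gives the first assertion of Theorem \ref{obstruct}. Openness follows from the continuity of $\E,\M,\P$ and the degree. The last assertion will follow from Theorem \ref{main} and the definition of $E_c$.

\subsection{Compactness}

The energy is invariant under scaling, so scaling cannot be used to compare different energies. Instead we stretch in the direction transverse to the motion.

\begin{lemma}[Strict monotonicity]\label{mono}
If $E_c<E<8\pi$ and $0<E'<E$, then $\kappa(E')<\kappa(E)$.
\end{lemma}

\begin{proof}
As $\kappa(E)>1$, we may assume that $\kappa(E')>1$. Consider a maximising sequence for $\kappa(E')$. By Proposition \ref{basic}(i), $\E_2$ is eventually bounded below along it by some $c_0>0$. Stretch each term by the factor $\lambda:=E/E'$ in the $x_2$ direction. The new energy is
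$$\lambda\E_1+\lambda^{-1}\E_2\le\lambda\E\Big(1-(1-\lambda^{-2})\frac{c_0}{E'}\Big)\le E,$$
while $\P^2/\M$ is multiplied by $\lambda$. So the ratio $\P^2/(\E\M)$ increases by at least a fixed factor greater than $1$.
\end{proof}

The following is our substitute for a profile decomposition. It is here that the bound $8\pi$ excludes bubbling.

\begin{proposition}[Splitting]\label{split}
Let $u^{(n)}\in\X$ be such that $(\E,\M,\P)(u^{(n)})\to(E,M,P)$ with $E<8\pi$, and $u^{(n)}-\n\rightharpoonup u-\n$ weakly in $H^1$. Then $u\in\X$, and with $E'':=E-\E(u)$ and $M'':=M-\M(u)$ we have
$$|P-\P(u)|\le\kappa_+(E'')\sqrt{E''M''}.$$
\end{proposition}

\begin{corollary}[Compactness]\label{compact}
Let $E_c<E<8\pi$. Then $\kappa_+(E)=\kappa(E)$ and $\G_E$ is non-empty. Any sequence in $\X$ along which $(\E,\M,\P)\to(E,1,\kappa(E)\sqrt E)$ has a subsequence which converges, after translations, to an element of $\G_E$.
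\end{corollary}

\begin{proof}
Let $u^{(n)}\in\X$ be any sequence along which $(\E,\M,\P)\to(E,1,\kappa_+(E)\sqrt E)$. Such sequences exist. Indeed, we can take maps of energy at most $E+1/n$ whose ratio in \eqref{kappa} tends to $\kappa_+(E)$, and normalise them by scaling and reflection. Their energies tend to $E$ by Lemma \ref{mono}.

Since $\kappa_+(E)>1$, Proposition \ref{nonvan} and Rellich's theorem let us translate and pass to a subsequence with a weak limit $u\not\equiv\n$. Write $E':=\E(u)>0$ and $M':=\M(u)$. Proposition \ref{split} gives
$$\kappa_+(E)\sqrt E\le\kappa_+(E)\sqrt{E'M'}+\kappa_+(E'')\sqrt{E''M''},$$
where $E'+E''=E$ and $M'+M''=1$. By Lemma \ref{mono} we have $\kappa_+(E'')<\kappa_+(E)$, and by Cauchy--Schwarz we have $\sqrt{E'M'}+\sqrt{E''M''}\le\sqrt E$. This forces $E''M''=0$ and then $E'M'=E$, so that $E'=E$ and $M'=1$. The convergence is therefore strong in $H^1$, and $\P(u)=\kappa_+(E)\sqrt E$. It follows that $\kappa_+(E)=\kappa(E)$ and $u\in\G_E$.
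\end{proof}

\subsection{Conclusion of the argument}

It remains to identify the extremisers.

\begin{proposition}[Euler--Lagrange equation]\label{el}
Let $E_c<E<8\pi$ and $U\in\G_E$. Then $U$ is smooth, $U-\n$ and all its derivatives decay exponentially, and
\begin{equation}\label{profile}
U\times\Delta U=-c\,\partial_1U+\omega\,\n\times U
\end{equation}
for some $c>0$ and $\omega>c^2/4$.
\end{proposition}

We can now prove Theorem \ref{main}. The bounds on $E_c$ come from Proposition \ref{location}, and part (i) is contained in Corollary \ref{compact}. Part (ii) follows from Proposition \ref{el}, since \eqref{profile} is the equation obtained by inserting the stated form of $\phi$ into \eqref{sm}.

Suppose that (iii) fails. Then there are $\eps>0$, classical Schr\"odinger maps $\phi^{(n)}$ and times $t_n$ such that
$$\dist_{H^1}(\phi^{(n)}(0),\G_E)\to0,\qquad \dist_{H^1}(\phi^{(n)}(t_n),\G_E)\ge\eps .$$
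By (i) and continuity, $\phi^{(n)}(0)\in\X$ for large $n$, and $(\E,\M,\P)(\phi^{(n)}(0))\to(E,1,\kappa(E)\sqrt E)$. By the conservation laws the same holds for $\phi^{(n)}(t_n)$. As $\G_E$ is translation invariant, this contradicts Corollary \ref{compact}.

\section{The momentum}\label{mom-sec}

We study the momentum one horizontal line at a time. For $u\in\X$, write $a=a_u$ and
$$T_j(s):=\frac12\int_\R|\partial_ju(x_1,s)|^2\,dx_1,\qquad \mu(s):=\int_\R(1-u_3(x_1,s))\,dx_1 ,$$
so that $\int T_j=\E_j$ and $\int\mu=\M$.

\begin{lemma}[Estimates on lines]\label{lines}
Let $u\in\X$.
\begin{itemize}
\item[(i)] The function $a$ is absolutely continuous and tends to zero at $\pm\infty$. We have $|a'|\le2\sqrt{T_1T_2}$ almost everywhere, and $\sup|a|\le\sqrt{\E_1\E_2}\le\E/2<4\pi$.
\item[(ii)] For almost every $s$ we have $4|\sin(a/4)|\le\sqrt{T_1\mu}$.
\item[(iii)] Let $0<\delta<1$ be such that $\E(u)<8\pi-2\pi\delta^2$. For almost every $s$ with $\sup_{x_1}|u(x_1,s)-\n|\le\delta$ we have
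\begin{equation}\label{local}
a(s)=\int_\R\frac{u_1\partial_1u_2-u_2\partial_1u_1}{1+u_3}(x_1,s)\,dx_1,\qquad |a(s)|\le\frac{\sqrt{T_1(s)\mu(s)}}{\sqrt{1-\delta^2/4}} .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from $|q|\le|\partial_1u||\partial_2u|$, the vanishing of the degree, and $2\sup|a|\le\int|a'|$.

For the other parts we may assume that $u$ is smooth and compactly supported. Indeed, along a suitable approximating sequence the functions $a$ converge uniformly, and the restrictions to almost every line converge in $H^1(\R)$; in (iii) we first increase $\delta$ slightly. Let $\gamma:=u(\cdot,s)$. This is a loop based at $\n$, and it bounds the restriction of $u$ to $\{x_2>s\}$, which has signed area $a(s)$.

Let $(\alpha,\beta):\R\to S^3\subset\C^2$ be the horizontal lift of $\gamma$ through the Hopf map
$$(\alpha,\beta)\mapsto(2\bar\alpha\beta,\ |\alpha|^2-|\beta|^2),$$
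starting from $(1,0)$. The curvature of the Hopf bundle is half the area form, so the lift ends at $(e^{\pm ia/2},0)$. Horizontality means that $(\alpha',\beta')$ is a complex multiple of $(-\bar\beta,\bar\alpha)$, and this vector has length $|\gamma'|/2$. Also $|\beta|^2=(1-\gamma_3)/2$. Therefore
$$2|\sin(a/4)|=|e^{ia/2}-1|\le\int|\alpha'|=\frac12\int|\beta||\gamma'|\le\frac12\sqrt{T_1\mu},$$
which is (ii).

The form $(u_1\,du_2-u_2\,du_1)/(1+u_3)$ is a primitive of the area form away from $-\n$. Suppose that $\gamma$ stays in the cap $\{|y-\n|\le\delta\}$, which has area $\pi\delta^2$. Then the two sides of the identity in \eqref{local} differ by $4\pi k$, where $k$ is the degree of $u|_{\{x_2>s\}}$ over any point outside the cap. The degree of $u|_{\{x_2<s\}}$ over such a point is $-k$. By the area formula,
$$\E(u)\ge\int|q|\ge2|k|(4\pi-\pi\delta^2),$$
so $k=0$. Finally, the integrand in \eqref{local} is bounded by $(1-u_3)^{1/2}(1+u_3)^{-1/2}|\partial_1u|$, and $1+u_3\ge2-\delta^2/2$. The inequality in \eqref{local} now follows from Cauchy--Schwarz.
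\end{proof}

\subsection{Proof of Proposition \ref{basic}}

Lemma \ref{lines}(i),(ii) give $|a|\le\sqrt{\Theta(a)T_1\mu}$. Hence $a$ is integrable, and
\begin{equation}\label{key}
\P^2\le\M\int_\R\Theta(a)T_1\,ds,
\end{equation}
which implies (i). If $u^{(n)}\to u$ in $\X$, then the functions $a$ converge uniformly. They are dominated by a fixed multiple of $T_1+\mu$, which converges in $L^1(\R)$. This proves continuity. Translation invariance and (ii) follow by a change of variables.

For a smooth family $u_\eps$ of maps into $S^2$ we have the identity
$$\partial_\eps q=\partial_1\big(u\cdot(\partial_\eps u\times\partial_2u)\big)+\partial_2\big(u\cdot(\partial_1u\times\partial_\eps u)\big).$$
So when the family decays at spatial infinity,
$$\partial_\eps a(s)=-\int_\R\partial_\eps u\cdot(u\times\partial_1u)(x_1,s)\,dx_1 .$$
Integrating in $s$ gives (iii) for smooth compactly supported $u$. The general case follows by approximation, after integrating the formula in $\eps$. Applying the same identity to a classical Schr\"odinger map gives
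$$\frac d{dt}\P(\phi)=-\int(\phi\times\Delta\phi)\cdot(\phi\times\partial_1\phi)=-\int\Delta\phi\cdot\partial_1\phi=0,$$
which is (iv). \qed

\subsection{Proof of Proposition \ref{location}}

Let $f\ne0$ be a real function which lies in every $H^k$ and has $\frac12\int f^2<8\pi$. Set
$$u=(\sin\rho\cos x_1,\ \sin\rho\sin x_1,\ \cos\rho),\qquad \rho(x)=\eps f(\eps x).$$
For small $\eps$ this map omits $-\n$, so it has degree zero. Since $\sin^2\rho=2(1-\cos\rho)-(1-\cos\rho)^2$, we have
\begin{align*}
\E-\M&=\frac12\int\big(|\nabla\rho|^2-(1-\cos\rho)^2\big)=\frac{\eps^2}2\int\Big(|\nabla f|^2-\frac14f^4\Big)+O_f(\eps^4),\\
\M&=\frac12\int f^2+O_f(\eps^2).
\end{align*}
Thus $u\in\X$, and \eqref{local} gives $\P=\M$. The ratio $\P^2/(\E\M)=\M/\E$ tends to $1$ as $\eps\to0$. Taking $f$ small, we conclude that $\kappa\ge1$ everywhere.

The ratio exceeds $1$ for small $\eps$ whenever $\int f^4>4\int|\nabla f|^2$. Since $\int Q^4=2\int|\nabla Q|^2$, this holds for $f=bQ$ when $b^2>2$, and the energy then tends to $\frac12b^2E_*$. Hence $\kappa(E)>1$ for $E>E_*$. The condition also holds for $f=\sqrt{23}(1+|x|^2)^{-2}$, because $23/7>16/5$. This verifies the claims made about \eqref{example}.

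Now let $u\in\X$ have $\E\le2\sqrt3\,\pi$. By \eqref{key}, the inequality $\P^2\le\E\M$ will follow once we show that
\begin{equation}\label{goal}
\int_\R(\Theta(a)-1)T_1\,ds\le\E_2 .
\end{equation}
Suppose first that $T_1>0$ almost everywhere. In the variable $\sigma=\int_{-\infty}^sT_1$, the function $a$ vanishes at both ends of $[0,\E_1]$, and $\int|\partial_\sigma a|^2\,d\sigma\le4\E_2$ by Lemma \ref{lines}(i). Wirtinger's inequality gives
\begin{equation}\label{wirt}
\int_\R a^2T_1\,ds\le\frac{4\E_1^2\E_2}{\pi^2}.
\end{equation}
In general we obtain \eqref{wirt} by adding a small positive integrable function to $T_1$ and taking limits.

Next, we have the expansion
$$\frac{x^2}{\sin^2x}-1=\sum_{k\ge1}\frac{2(2k-1)\zeta(2k)}{\pi^{2k}}x^{2k}=\frac{x^2}3+\frac{x^4}{15}+\cdots .$$
The ratio of consecutive coefficients is $1/5$ at the first step, and at most $5/(3\pi^2)<1/5$ afterwards. Since $a^2\le\E_1\E_2\le3\pi^2<80$, it follows that
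$$\Theta(a)-1\le\frac{a^2/48}{1-\E_1\E_2/80}.$$
In view of \eqref{wirt}, the bound \eqref{goal} is thus reduced to
$$\frac{\E_1^2}{12\pi^2}+\frac{\E_1\E_2}{80}\le1 .$$
As $6\pi^2<80$, the left-hand side is at most $(\E_1^2+2\E_1\E_2)/(12\pi^2)\le\E^2/(12\pi^2)\le1$. \qed

\subsection{Proof of Proposition \ref{nonvan}}

Write $v:=u-\n$, and allow constants to depend on $E_0,M_0,\eta_0$. Choose $0<\delta<1$ so small that $E_0<8\pi-2\pi\delta^2$ and
$$\big((1-\delta^2/4)^{-1/2}-1\big)\sqrt{E_0M_0}\le\eta_0/2 .$$
By \eqref{local}, the lines on which $\sup|v|\le\delta$ contribute at most $\sqrt{\E\M}+\eta_0/2$ to $|\P|$. On almost every other line we have
$$\delta^3\le\sup_{x_1}|v|^3\lesssim\int_\R|v|^2|\partial_1v|\,dx_1 .$$
So the remaining values of $s$ form a set of measure $O(\delta^{-3}\|v\|_{L^4}^2)$, and on this set $|a|\le4\pi$. We conclude that $\|v\|_{L^4}\gtrsim1$.

Summing the Gagliardo--Nirenberg inequality over a boundedly overlapping cover by unit discs gives
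$$\|v\|_{L^4}^4\lesssim\|v\|_{H^1}^2\sup_{x_0}\|v\|_{L^2(B(x_0,1))}^2 .$$
Hence $\|v\|_{L^2(B(x_0,1))}\gtrsim1$ for some $x_0$. Finally, the Poincar\'e inequality on $B(x_0,R)$ gives
$$\|v\|_{L^2(B(x_0,1))}\lesssim R\|\nabla v\|_{L^2(B(x_0,R))}+R^{-1}\|v\|_{L^2}$$
for $R\ge1$, and the claim follows on taking $R$ large. \qed

\section{Extremisers}\label{ext-sec}

\subsection{Proof of Proposition \ref{split}}\label{split-sec}

Let $\eta>0$ be small; constants will be independent of $\eta$ and $n$. The sequence is bounded in $H^1$ and $\int^\infty dR/R$ diverges. So we can find $R_*$, depending on $\eta$ but not on $n$, and radii $R_n\in[1/\eta,R_*]$ such that
$$\int_{|x|=R_n}\big(|\nabla u^{(n)}|^2+|u^{(n)}-\n|^2\big)\le\frac\eta{R_n}.$$
Passing to a subsequence, we may assume that $R_n\to R$.

Set $g_n(x):=u^{(n)}(R_nx/|x|)-\n$. By the Sobolev inequality on the circle, $|g_n|^2\lesssim\eta$. We may therefore define
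\begin{align*}
u^{(n)}_\inn&:=\begin{cases}u^{(n)},&|x|\le R_n,\\ \Pi\big(\n+(R_n+1-|x|)_+\,g_n\big),&|x|>R_n,\end{cases}\\
u^{(n)}_\out&:=\begin{cases}\Pi\big(\n+(|x|-R_n+1)_+\,g_n\big),&|x|<R_n,\\ u^{(n)},&|x|\ge R_n .\end{cases}
\end{align*}
Each of the two collars that we have attached has energy and mass $O(\eta/R_n)$. Thus the function
$$d_n:=q(u^{(n)}_\inn)+q(u^{(n)}_\out)-q(u^{(n)})$$
is supported in the closure of $B(0,R_n+1)$ and has $L^1$ norm $O(\eta/R_n)$. Its integral is a multiple of $4\pi$, and so it vanishes. The two pieces therefore have opposite degrees. Their energies add up to less than $8\pi$ when $\eta$ is small and $n$ is large, so both degrees are zero, and both pieces lie in $\X$. By \eqref{pdef} and Fubini's theorem, the defect in the additivity of $\P$ is $\int x_2d_n=O(\eta)$. Hence
\begin{equation}\label{add}
F(u^{(n)})=F(u^{(n)}_\inn)+F(u^{(n)}_\out)+O(\eta)\qquad\hbox{for }F=\E,\M,\P .
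\end{equation}

The maps $u^{(n)}_\inn$ are supported in a fixed disc. Along a subsequence they converge weakly to some $w$, and their masses converge to $\M(w)$. We now use a result of Brezis, Coron and Lieb \cite[Appendix E]{bcl}: along a further subsequence, the measures $q(u^{(n)}_\inn)\,dx$ converge weakly to
$$q(w)\,dx+4\pi\sum_{l=1}^Lk_l\,\delta_{y_l},$$
for finitely many distinct points $y_l$ and integers $k_l$. Integrating, we get $\deg w+\sum k_l=0$. Any weak limit of the energy densities dominates both $\frac12|\nabla w|^2\,dx$ and $4\pi\sum|k_l|\delta_{y_l}$, and these two measures are mutually singular. Hence
$$4\pi|\deg w|+4\pi\sum_l|k_l|\le\E(w)+4\pi\sum_l|k_l|<8\pi .$$
It follows that $\deg w$ and all the $k_l$ vanish. So $w\in\X$. For compactly supported maps we have $\P=\int x_2q$, and therefore $\P(u^{(n)}_\inn)\to\P(w)$.

We now apply the definition of $\kappa$ to $u^{(n)}_\out$, and use \eqref{add} and the weak lower semicontinuity of the energy. This gives
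$$|P-\P(w)|\le\kappa(E_\eta)\sqrt{E_\eta M_\eta}+C\eta,$$
where $E_\eta:=E-\E(w)+C\eta$ and $M_\eta:=M-\M(w)+C\eta$.

Finally, $w$ agrees with $u$ on $B(0,R)$, where $R\ge1/\eta$, and it has energy and mass $O(\eta)$ outside this disc. Thus $w\to u$ in $H^1$ as $\eta\to0$. In particular $\deg u=0$, so $u\in\X$, and $\P(w)\to\P(u)$. Letting $\eta\to0$ gives the claim. \qed

\subsection{Proof of Proposition \ref{el}}

Let $\delta\E,\delta\M,\delta\P$ denote the first variations at $U$ along $\Pi(U+\eps\zeta)$, viewed as linear functionals of $\zeta\in C_c^\infty$. The functional $\delta\E$ is not zero. Otherwise $U$ would be a finite energy harmonic map of degree zero, and hence constant.

The map $U$ maximises $\log\P-\frac12\log\M-\frac12\log\E$ subject to $\E\le E$. By the Lagrange multiplier rule for an inequality constraint,
$$\frac{\delta\P}\P-\frac{\delta\M}{2\M}=\nu\,\delta\E\qquad\hbox{for some }\nu\ge\frac1{2E}.$$
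Thus $\delta\E-c\,\delta\P+\omega\,\delta\M=0$, where $c:=1/(\nu\P)$ and $\omega:=1/(2\nu\M)$ are positive. Moreover
$$\frac{c^2}{4\omega}=\frac{\M}{2\nu\P^2}\le\frac{E\M}{\P^2}=\frac1{\kappa(E)^2}<1 .$$
By Proposition \ref{basic}(iii), $U$ is a weak solution of
\begin{equation}\label{weak}
-\Delta U=|\nabla U|^2U+F,\qquad F:=-c\,U\times\partial_1U+\omega(\n-U_3U)\in L^2(\R^2).
\end{equation}

The first term on the right equals $\Omega\cdot\nabla U$, where $\Omega^{kl}:=U_k\nabla U_l-U_l\nabla U_k$ is antisymmetric and square integrable. We use the following form of the regularity theory of H\'elein and Rivi\`ere, due to Sharp and Topping \cite{sht}. If $v\in H^1$ solves $-\Delta v=\Omega\cdot\nabla v+F$ on the unit disc, with $\Omega\in L^2$ antisymmetric and $F\in L^{3/2}$, then $v\in W^{2,3/2}_{\rm loc}$. If $\|\Omega\|_{L^2}$ is small, then in addition
$$\|v\|_{W^{2,3/2}(B(0,1/2))}\lesssim\|F\|_{L^{3/2}}+\|v\|_{L^1}.$$
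Apply this to $v=U-\n$ on every unit disc. We get $\nabla U\in L^6_{\rm loc}$, after which linear elliptic estimates can be iterated. Thus $U$ is smooth, and $U-\n$ and all its derivatives tend to zero at infinity. Taking the cross product of \eqref{weak} with $U$ gives \eqref{profile}.

To obtain exponential decay, set $y:=e^{-icx_1/2}(U_1+iU_2)$ and $\gamma:=\omega-c^2/4>0$. The first two components of \eqref{weak} give
$$|(-\Delta+\gamma)y|\le o(1)(|y|+|\nabla y|)\qquad\hbox{as }|x|\to\infty .$$
Hence $\Delta|y|^2\ge\gamma|y|^2$ outside a large disc, and $y$ decays exponentially by the maximum principle. So does $U-\n$, and the decay of its derivatives follows by interpolation. \qed

\section{General targets}\label{gen-sec}

We now prove Theorem \ref{general}. Let $h$ be the metric of $N$, and let $z$ be K\"ahler normal coordinates centred at $p$, with $h(0)$ the Euclidean metric. In these coordinates the equation reads
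\begin{equation}\label{coord}
\partial_tz=i\Delta z+i\Gamma(z)(\partial_jz,\partial_jz).
\end{equation}
Here $\Gamma(z)$ is symmetric and complex bilinear, and
$$\Gamma(z)=\Gamma_1(\bar z)+\Gamma_2(z,\bar z)+O(|z|^3),$$
with $\Gamma_1$ linear and $\Gamma_2$ quadratic. For a unit vector $\xi$, the number $-2\langle\Gamma_1(\bar\xi)(\xi,\xi),\xi\rangle$ is the holomorphic sectional curvature of $\xi$, and $\Gamma_1(\bar\xi)(\xi,\xi)$ is a fixed multiple of the gradient of this quartic form. We fix a unit vector $\xi$ at which the maximum $K$ is attained. Then
\begin{equation}\label{dir}
\Gamma_1(\bar\xi)(\xi,\xi)=-\tfrac K2\,\xi .
\end{equation}
Throughout this section we use the variables
$$\theta:=x_1-t,\qquad \tau:=\eps^2t,\qquad y:=\eps(x_1-2t,x_2).$$
For any integer $l$ we have
\begin{equation}\label{harm}
(\partial_t-i\Delta)\big(e^{il\theta}f(\tau,y)\big)=e^{il\theta}\big(i(l^2-l)+2\eps(l-1)\partial_{y_1}+\eps^2(\partial_\tau-i\Delta_y)\big)f .
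\end{equation}

\subsection{Symmetric targets}

We start with part (ii). Here we can take the metric to be $e^{2\sigma(|z|^2)}|dz|^2$ near $p$, with $\sigma$ smooth and $\sigma(0)=0$. Then $\Gamma(z)=2\sigma'(|z|^2)\bar z$ and $K=-4\sigma'(0)$. By \eqref{harm}, the function $z=\eps e^{i(\theta+\tau)}w(y)$ solves \eqref{coord} if
\begin{equation}\label{ift}
-\Delta w+w=2\sigma'(\eps^2|w|^2)\,\bar w\,\big(-w^2+2i\eps w\,\partial_1w+\eps^2\partial_jw\,\partial_jw\big).
\end{equation}
When $\eps=0$ this has the solution $w=\sqrt{2/K}\,Q$.

Near this solution, the difference of the two sides of \eqref{ift} is a smooth function of $(\eps,w)$ from $\R\times H^3$ to $H^1$. It preserves the symmetries
$$w(-y_1,y_2)=\overline{w(y_1,y_2)},\qquad w(y_1,-y_2)=w(y_1,y_2).$$
Its linearisation in $w$ is $-\Delta+1-3Q^2$ on the real part and $-\Delta+1-Q^2$ on the imaginary part. These operators are Fredholm of index zero. Their kernels are spanned by $\partial_1Q,\partial_2Q$ and by $Q$ respectively \cite{w2}, \cite{kwong}. In our symmetry class the real part is even in both variables and the imaginary part is odd in $y_1$, so the linearisation is invertible there.

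The implicit function theorem now gives solutions $w=\sqrt{2/K}\,Q+O_{H^3}(\eps)$ of \eqref{ift}. They lie in every $H^k$ by elliptic regularity. The energy of the resulting map is $\frac12\int|w|^2+O(\eps)=E_*/K+O(\eps)$, which proves (ii).

\subsection{An approximate solution}

We turn to part (i). Fix a large $T$. From now on we work on the interval $0\le t\le T/\eps^2$, and constants may depend on $T$ and on the number $k$ of derivatives. We look for an approximate solution of \eqref{coord} of the form
$$Z:=e^{i\theta}(\eps w_0+\eps^2w_1)+\eps^4(e^{2i\theta}w_2+e^{4i\theta}w_4)+z_0,\qquad w_0:=\sqrt{2/K}\,e^{i\tau}Q(y)\,\xi,$$
where $w_1,w_2,w_4$ are functions of $(\tau,y)$.

By \eqref{dir} and \eqref{harm}, the terms of order $\eps^3$ in \eqref{coord} cancel. The terms of order $\eps^4$ in the nonlinearity have the form
$$\eps^4\big(e^{i\theta}(\mathcal Lw_1+g_1)+g_0+e^{2i\theta}g_2+e^{4i\theta}g_4\big).$$
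Here $\mathcal L$ is a real-linear multiplication operator. Its coefficients and the functions $g_l$ are determined by $w_0$, and are smooth in $\tau$ and Schwartz in $y$. The term $g_0$ comes from the part of $\Gamma_2$ which is quadratic in $\bar z$, so it does not depend on $\tau$.

We cancel these terms by setting $w_l:=g_l/(i(l^2-l))$ for $l=2,4$, and solving
$$(\partial_\tau-i\Delta_y)w_1=\mathcal Lw_1+g_1,\qquad(\partial_t-i\Delta)z_0=\eps^4g_0(y)$$
with zero initial data. The function $w_1$ is bounded in every $H^k$ for $0\le\tau\le T$. For $z_0$, Duhamel's formula gives
$$|\widehat{z_0}(t,\eps\eta)|\le|\widehat{g_0}(\eta)|\min\Big(T,\frac{2\eps}{|2\eta_1-\eps|\eta|^2|}\Big).$$
On the region $|\eta|\le1/(2\eps)$, the function $2\eta_1-\eps|\eta|^2$ has $\eta_1$-derivative at least $1$. So the square of the minimum has integral $O(\eps)$ in $\eta_1$ there. As $\widehat{g_0}$ is Schwartz, we obtain $\|z_0\|_{H^k}\lesssim\eps^{3/2}$.

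Let $r:=\partial_tZ-i\Delta Z-i\Gamma(Z)(\partial_jZ,\partial_jZ)$ be the error. It consists of terms of two kinds. Those of the first kind are $\eps^5$ times a function bounded in $L^2_y$, and so are $O(\eps^4)$ in $L^2_x$. Those of the second kind are $O(\eps^2(|z_0|+|\nabla z_0|))$. Thus
\begin{equation}\label{approx}
\|r\|_{L^2}\lesssim\eps^{7/2},\qquad \|Z\|_{H^k}\lesssim1,\qquad \|Z\|_{W^{2,\infty}}+\|\partial_tZ\|_{L^\infty}\lesssim\eps .
\end{equation}

\subsection{Comparison with an exact solution}

We need an energy estimate which does not lose derivatives. Let $Y$ be any map obeying the last bound in \eqref{approx}. Define
$$D_j:=\partial_j+\Gamma(Y)(\partial_jY,\cdot),\qquad\|f\|_Y^2:=\int h(Y)(f,f).$$
Since $N$ is K\"ahler, $iD_jD_j$ is skew-adjoint with respect to this norm. We also have $\partial_t(h(Y))=O(\eps^2)$ and
$$D_jD_jf=\Delta f+2\Gamma(Y)(\partial_jY,\partial_jf)+O(\eps^2|f|).$$
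Consequently
\begin{equation}\label{energy}
\partial_tf=i\Delta f+2i\Gamma(Y)(\partial_jY,\partial_jf)+F\quad\Longrightarrow\quad\frac d{dt}\|f\|_Y\lesssim\eps^2\|f\|_Y+\|F\|_{L^2}.
\end{equation}

Let $z$ be the classical Schr\"odinger map with $z(0)=Z(0)$. By the local theory \cite{dw}, \cite{mcg}, it persists as long as its Sobolev norms remain bounded. Set $v:=z-Z$, and make the bootstrap assumption $\|v\|_{W^{2,\infty}}\le\eps$.

First apply \eqref{energy} with $Y=z$ and $f=\partial^\alpha z$, for $|\alpha|\le k$. The term $F$ is then at least cubic in $z$. It carries at most $k+2$ derivatives in total and, when $k\ge1$, at most $k$ on any one factor. The Gagliardo--Nirenberg--Moser inequalities give
$$\|F\|_{L^2}\lesssim\|z\|_{W^{2,\infty}}^2\|z\|_{H^k}\lesssim\eps^2\|z\|_{H^k}.$$
By Gronwall's inequality, $\|z\|_{H^k}\lesssim1$ for every $k$.

Next apply \eqref{energy} with $Y=Z$ and $f=v$. Now
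$$F=i\Gamma(Z)(\partial_jv,\partial_jv)+i(\Gamma(z)-\Gamma(Z))(\partial_jz,\partial_jz)-r .$$
Since $\|\nabla v\|_{L^4}^2\lesssim\|v\|_{L^2}\|\nabla^2v\|_{L^\infty}$, we have $\|F\|_{L^2}\lesssim\eps^2\|v\|_{L^2}+\eps^{7/2}$. Gronwall's inequality gives $\|v\|_{L^2}\lesssim\eps^{3/2}$. Interpolating with the $H^{24}$ bound yields $\|v\|_{H^4}\lesssim\eps^{5/4}$, which improves the bootstrap assumption when $\eps$ is small.

The solution therefore exists on $[0,T/\eps^2]$, and $\|z-\eps e^{i\theta}w_0\|_{H^4}\lesssim\eps$ there. As $\eps\to0$, its energy tends to $\frac12\int|w_0|^2\,dy=E_*/K$, while
$$\int_0^{T/\eps^2}\!\!\int_{\R^2}|\nabla z|_h^4\,dx\,dt\to\frac{4T}{K^2}\int_{\R^2}Q^4 .$$
Since $T$ was arbitrary, every $E>E_*/K$ is bad. This completes the proof of Theorem \ref{general}. \qed

\end{document}
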